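\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Algebraic matroids and Hirzebruch's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Hirzebruch's inequality for complex configurations of $n$ points holds for algebraic matroids in every characteristic $p\geq 3n^2$, and that it holds with relative error $O(n^2/p^2)$ for every $p\geq n$. A version in higher rank yields Sylvester--Gallai theorems in positive characteristic. In particular, a matroid on $n$ elements that is algebraic in characteristic $p$ and has no two-point line has rank $O(1+\log n/\log p)$, which is optimal up to the constant.

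For the proof, we select a linear matroid from the Frobenius flock of an algebraic representation, and attach to it a sheaf on the projective plane which is nearly semistable as long as the Frobenius map is too large to interfere.
\end{abstract}

\maketitle

\section{Introduction}

Serre asked whether a finite set of points in complex projective space must lie in a plane if no line contains exactly two of the points. Kelly \cite{Kelly} proved that it must, by means of an inequality which Hirzebruch \cite{Hirzebruch} had derived from the theory of complex surfaces. Consider $n$ points in the complex plane, at most $2n/3$ of them collinear, and let $t_k$ be the number of lines containing exactly $k$ of them. In the strengthened form due to Langer and Bojanowski \cite{Langer03,Bojanowski}, the inequality reads
\begin{equation}\label{eq:hirz}
t_2+\tfrac34t_3\ \geq\ n+\sum_{k\geq5}\left(\tfrac14k^2-k\right)t_k .
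\end{equation}
Since each pair of points lies on one line, \eqref{eq:hirz} is equivalent to $\sum_L|L|^2\geq\frac43n^2$, where $L$ runs through the lines of the configuration.

Finite projective spaces show that both results fail in characteristic $p$. But how many points does it take to detect the characteristic? The known proofs say little about this. They rest on the Bogomolov--Miyaoka--Yau inequality, on parabolic bundles \cite{Panov,dBP1}, or on Hermitian inner products \cite{DSW,DGOS,dBP2}. Langer \cite{Langer16} extended the first approach to arrangements that lift modulo $p^2$, and Grosu \cite{Grosu} transfers configurations from $\mathbb{F}_p$ to $\mathbb{C}$ when $n$ is at most an iterated logarithm of $p$. For Serre's question, the rank of a configuration without two-point lines is $O(\log n)$ over every field \cite{SS}, and at most $\mathrm{poly}(p)+O(\log_pn)$ over the prime field $\mathbb{F}_p$ \cite{BDSS}. Neither bound is constant when $n$ is a small power of $p$.

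The question is harder still for {\em algebraic} matroids, which in positive characteristic need not be linear over any field. Recognizing them is undecidable \cite{BY}, and few necessary conditions are known that apply to all of them. One is due to Bollen, Draisma and Pendavingh \cite{BDP}: an algebraic representation gives rise to a {\em Frobenius flock} of linear matroids, organized by the {\em Lindstr\"om valuation}. They deduced that rigid algebraic matroids are linear. For a matroid that is not rigid, every member of the flock may be very degenerate.

In this paper we show that one well-chosen member nevertheless controls the lines of the matroid. Call a matroid of rank $r$ on $n$ elements {\em uniformly dense} if each set $I$ has rank at least $r|I|/n$. Our main result (Theorem~\ref{thm:main}) is that a simple, uniformly dense matroid of rank $r\geq3$ which is algebraic in characteristic $p\geq n$ satisfies
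\[
\sum_L|L|^2\ \geq\ \left(2-\frac2r-\frac{r}{2\lfloor p/n\rfloor^2}\right)n^2 .
\]
A hypothesis of the form $n=O(p)$ cannot be avoided (Example~\ref{ex:sharp}). For simple matroids on $n$ elements that are algebraic in characteristic $p$, we obtain the following.
\begin{itemize}
\item If the rank is $3$, no line has more than $2n/3$ points, and $p\geq3n^2$, then \eqref{eq:hirz} holds exactly (Corollary~\ref{cor:hirz}).
\item If the rank is at least $4$ and $p\geq2n^{3/2}$, or the rank is at least $5$ and $p\geq5n$, then there is a two-point line (Theorem~\ref{thm:kelly}).
\item If the rank is $r$ and there is no two-point line, then $n+1\geq(1+p/5)^{\lfloor r/5\rfloor}$ (Theorem~\ref{thm:growth}).
\end{itemize}
To our knowledge, these statements are new even for linear matroids.

The proof has two parts. To a linear matroid we attach a sheaf on $\PP^2$, whose sections are vectors of polynomials that satisfy one linear condition to order $m$ along each line of an arrangement. Such sheaves go back to Ziegler's multiarrangements \cite{Ziegler}, and their second Chern class is a sum of local terms, as in \cite{ATW}. If the sheaf were semistable, Bogomolov's inequality would finish the argument, much as in Panov's proof \cite{Panov}. We bound its instability by differentiating sections, a device familiar from Faltings and W\"ustholz \cite{FW} and, for multiarrangements of rank two, from Abe \cite{Abe}. The key observation is that this works in characteristic $p$ whenever $mn\leq p$: a subsheaf that is closed under differentiation is either constant or has too negative a degree to matter. In the second part, we minimize a discrete convex function to find a uniformly dense member of the flock, and we show that the inequality passes from this member back to the algebraic matroid.

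For linear matroids, the first part also gives the Szemer\'edi--Trotter bound when $p\geq3n^2$ (Theorem~\ref{thm:st}); compare the weaker exponent of Stevens and de Zeeuw \cite{SdZ}, which holds in a larger range. We recall, but have not been able to verify, a recent announcement by M.~Lewko of a Szemer\'edi--Trotter theorem over arbitrary fields in a wider range than ours. We use nothing from it, and claim no priority for Theorem~\ref{thm:st}.

\section{Preliminaries}

\subsection{Matroids}
We follow Oxley \cite{Oxley}. The rank function of a matroid $M$ on $E$ is denoted by $r_M$, and a {\em line} is a flat of rank $2$. If $M$ is simple with $n$ elements, then
\begin{equation}\label{eq:pairs}
\sum_L|L|(|L|-1)=n(n-1),
\end{equation}
where $L$ runs through the lines. We write $t_k$ for the number of lines with $k$ elements. A matroid $N$ on $E$ is a {\em weak image} of $M$ if $r_N\leq r_M$.

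Let $e_I\in\Z^E$ be the indicator vector of $I\subseteq E$, and put $\one:=e_E$. By Edmonds' description of the base polytope \cite[Chapter 40]{Schrijver}, a matroid of rank $r$ on $n$ elements is uniformly dense if and only if $\frac rn\one$ is a convex combination of indicator vectors of bases. A simple matroid of rank $3$ is uniformly dense if and only if each line has at most $2n/3$ elements.

\subsection{The Lindstr\"om valuation}
A matroid is {\em algebraic in characteristic $p$} if its independent sets are the algebraically independent subsets of some family of elements in a field extension of characteristic $p$. This property passes to minors \cite[Section 6.7]{Oxley}. In characteristic $0$, algebraic matroids are linear \cite{Ingleton}. In positive characteristic we use the following summary of \cite[Theorems 7, 34 and 38, Lemmas 12 and 16]{BDP}.

\begin{theorem}[Bollen, Draisma and Pendavingh]\label{thm:flock}
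Let $M$ be a matroid on $E$ that is algebraic in characteristic $p>0$. Then there is an integer-valued function $\nu$ on the bases of $M$ with the following properties. For $\alpha\in\Z^E$, put
\[
g(\alpha):=\max\{e_B^T\alpha-\nu(B): B\text{ a basis of }M\}.
\]
\begin{enumerate}
\item The bases that attain this maximum are the bases of a matroid $M_\alpha$, which is linear over an algebraically closed field of characteristic $p$.
\item We have $g(\alpha+e_I)=g(\alpha)+r_{M_\alpha}(I)$ for all $I\subseteq E$.
\end{enumerate}
\end{theorem}

\subsection{Sheaves on the projective plane}
Let $K$ be an algebraically closed field of any characteristic, and let $\EE$ be a torsion-free coherent sheaf of rank $r$ on $\PP^2=\PP^2_K$. We regard $\deg\EE=c_1(\EE)$ and $\ch_2(\EE)$ as numbers, and stability always means slope stability. We list the slopes of the Harder--Narasimhan factors of $\EE$ as
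\[
\mu_1(\EE)\geq\dots\geq\mu_r(\EE),
\]
repeating each slope according to the rank of its factor, so that $\sum_i\mu_i(\EE)=\deg\EE$. Let $\EE^{\geq\tau}$ be the step of the filtration that collects the slopes $\geq\tau$. It is a saturated subsheaf. We use two standard facts \cite[Section 1.6]{HL}.
\begin{itemize}
\item[(S1)] There is no nonzero map from a torsion-free sheaf with all slopes $\geq\tau$ to one with all slopes $<\tau$. Hence if $\EE\subseteq\EE'$ have equal rank, then $\EE^{\geq\tau}\subseteq\EE'^{\geq\tau}$ for all $\tau$, and $\mu_i(\EE)\leq\mu_i(\EE')$ for all $i$.
\item[(S2)] The Harder--Narasimhan filtration has a refinement with the same slopes whose factors are torsion-free and stable.
\end{itemize}
On $\PP^2$, Bogomolov's inequality is valid in every characteristic. We recall the well-known argument (see \cite{DLP}).

\begin{lemma}\label{lem:bog}
We have $2\ch_2(\EE)\leq\sum_i\mu_i(\EE)^2$.
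\end{lemma}
\begin{proof}
By (S2) and additivity, we may assume that $\EE$ is stable. Then $\operatorname{Hom}(\EE,\EE)=K$, and $\operatorname{Ext}^2(\EE,\EE)$ is dual to $\operatorname{Hom}(\EE,\EE(-3))=0$. By Riemann--Roch,
\[
r^2+2r\ch_2(\EE)-(\deg\EE)^2=\chi(\EE,\EE)\leq1 .
\]
Thus $2\ch_2(\EE)\leq(\deg\EE)^2/r$, as required.
\end{proof}

\section{Sheaves from line arrangements}\label{sec:sheaves}

Throughout this section, $K$ is algebraically closed of characteristic $p\geq0$, and $S=K[x_0,x_1,x_2]$. We fix
\begin{itemize}
\item distinct lines $H_1,\dots,H_t$ in $\PP^2$, with equations $h_1,\dots,h_t\in S$;
\item nonzero vectors $v_1,\dots,v_t$ in a vector space $V$ of dimension $r$; and
\item positive integers $b_1,\dots,b_t$, with sum $n$.
\end{itemize}
No relation between the lines and the vectors is assumed. We call these data {\em balanced} if
\[
\sum_{j:\,v_j\in W}b_j\ \leq\ \frac nr\dim W\qquad\text{for each subspace }W\subseteq V.
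\]
For $a\in\Z_{\geq0}^t$, consider the graded $S$-module
\[
D_a:=\{\theta\in V^*\otimes S:\ h_j^{a_j}\text{ divides }\theta(v_j)\text{ for all }j\},
\]
and let $\EE_a\subseteq V^*\otimes\OO$ be the associated sheaf. It is torsion-free of rank $r$.

We will compute $\ch_2(\EE_a)$ from the intersection points of the arrangement, and then bound it from above by controlling the slopes of $\EE_a$.

\subsection{The Chern character}
Let $x$ be a point on at least two of the lines, and put $J_x:=\{j:x\in H_j\}$. In affine coordinates centered at $x$, the $h_j$ with $j\in J_x$ become linear forms in $R=K[y,z]$. The map $\theta\mapsto(\theta(v_j))_j$ gives an exact sequence of graded $R$-modules
\begin{equation}\label{eq:local}
0\to D_{a,x}\to V^*\otimes R\to\bigoplus_{j\in J_x}R/(h_j^{a_j})\to C_x\to0 .
\end{equation}
The cokernel $C_x$ is supported at the origin, and so has finite length. The image of the middle map has no submodule of finite length other than $0$. Hence $D_{a,x}$ has depth $2$, so that
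\[
D_{a,x}\cong R(-d_1)\oplus\dots\oplus R(-d_r)
\]
for certain integers $d_i\geq0$. We call these the {\em exponents at $x$}, and we put
\[
w_x:=\Big(\sum_id_i\Big)^2-\sum_id_i^2 .
\]
Let $W_x$ be the span of the $v_j$ with $j\in J_x$. Then $D_{a,x}$ is the direct sum of $W_x^\perp\otimes R$ and the analogous submodule of $W_x^*\otimes R$. In particular, at most $\dim W_x$ exponents are nonzero.

\begin{lemma}\label{lem:chern}
The exponents at $x$ sum to $\sum_{j\in J_x}a_j$. Moreover, $\deg\EE_a=-\sum_ja_j$, and
\[
\sum_xw_x=\Big(\sum_ja_j\Big)^2-2\ch_2(\EE_a).
\]
\end{lemma}
\begin{proof}
Let $C_x(q)$ be the Hilbert series of $C_x$. From \eqref{eq:local} we get
\[
\sum_i(q^{d_i}-1)-\sum_{j\in J_x}(q^{a_j}-1)=(1-q)^2C_x(q).
\]
Substitute $q=e^u$ and compare the coefficients of $u$ and $u^2$. This gives
\[
\sum_id_i=\sum_{j\in J_x}a_j\qquad\text{and}\qquad \sum_id_i^2=\sum_{j\in J_x}a_j^2+2\dim C_x .
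\]
Consequently $w_x=\sum a_ja_k-2\dim C_x$, where the sum is over the ordered pairs of distinct $j,k\in J_x$.

Globally, there is an exact sequence
\[
0\to\EE_a\to V^*\otimes\OO\to\bigoplus_j\OO_{a_jH_j}\to\mathcal C\to0,
\]
in which $\mathcal C$ is supported at the intersection points and has stalks $C_x$. The sheaf $\OO_{a_jH_j}$ has $c_1=a_j$ and $\ch_2=-a_j^2/2$. So $\deg\EE_a=-\sum_ja_j$, and
\[
2\ch_2(\EE_a)=\sum_ja_j^2+2\sum_x\dim C_x .
\]
Any two of the lines meet in exactly one point, and the lemma follows by summing the formula for $w_x$.
\end{proof}

\subsection{The slopes}
For the rest of this section we assume that the data are balanced. We fix a positive integer $m$ such that
\begin{equation}\label{eq:small}
p=0\qquad\text{or}\qquad p\geq mn,
\end{equation}
and we put $a:=mb$ and $\EE:=\EE_a$. Then $\EE$ has slope $-mn/r$.

Let $F$ be the fraction field of $S$. A subsheaf $\GG\subseteq V^*\otimes\OO$ of rank $s$ determines an $s$-dimensional subspace $\GG_F\subseteq V^*\otimes F$, spanned by the sections of its twists. The derivations $\partial_i=\partial/\partial x_i$ act on $V^*\otimes F$ through the second factor. We call $\GG$ {\em horizontal} if $\partial_i\GG_F\subseteq\GG_F$ for $i=0,1,2$.

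The next lemma is the only place where we use the characteristic.

\begin{lemma}\label{lem:horizontal}
Let $\GG\subseteq\EE$ be a saturated subsheaf of rank $s\geq1$ with $\deg\GG>-smn/r$. Then $\GG$ is not horizontal.
\end{lemma}
\begin{proof}
Suppose that it is. The inclusion of $\GG$ in $V^*\otimes\OO$ induces a nonzero map $\det\GG\to\bigwedge^sV^*\otimes\OO$. So $\GG_F$ has a Pl\"ucker vector $\omega$ whose coordinates are forms of degree $-\deg\GG<mn$.

As $\GG$ is horizontal, each $\partial_i\omega$ is an $F$-multiple of $\omega$. Hence the ratio of any two nonzero coordinates of $\omega$ is killed by all $\partial_i$. If $p=0$, such a ratio is constant. If $p>0$, it is a $p$-th power in $F$, so in lowest terms its numerator and denominator are $p$-th powers. These have degree less than $mn\leq p$, and again the ratio is constant.

Therefore $\GG_F=U\otimes F$ for a subspace $U\subseteq V^*$ of dimension $s$, and $\GG=\EE\cap(U\otimes\OO)$ by saturation. The condition along $H_j$ is vacuous on $U\otimes\OO$ if $v_j\in U^\perp$, and otherwise it lowers the degree by $mb_j$. Since the data are balanced,
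\[
\deg\GG=-m\sum_{j:\,v_j\notin U^\perp}b_j\ \leq\ -m\Big(n-\frac nr(r-s)\Big)=-\frac{smn}r,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:spread}
We have $\mu_1(\EE)-\mu_r(\EE)\leq n$.
\end{lemma}
\begin{proof}
Let $a':=a-(1,\dots,1)$ and $\EE':=\EE_{a'}$, and write $\mu_s,\mu_s'$ for the slopes of $\EE,\EE'$. Then $\EE\subseteq\EE'$. By (S1) and Lemma~\ref{lem:chern},
\begin{equation}\label{eq:gain}
\mu_s'\geq\mu_s\ \text{ for all }s,\qquad\text{and}\qquad\sum_s(\mu_s'-\mu_s)=t\leq n .
\end{equation}
We claim that $\mu'_{s+1}\geq\mu_s$ for $s=1,\dots,r-1$. If $\mu_s=\mu_{s+1}$, this follows from \eqref{eq:gain}. So suppose that $\mu_s>\mu_{s+1}$, and put
\[
\GG:=\EE^{\geq\mu_s}\qquad\text{and}\qquad\GG':=\EE'^{\geq\mu_s}.
\]
Then $\GG$ has rank $s$, its slope exceeds that of $\EE$, and $\GG\subseteq\GG'$.

Differentiation lowers the order of vanishing along a line by at most one, so $\partial_iD_a\subseteq D_{a'}$. Consider the map
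\[
D_a\cap\GG_F\ \longrightarrow\ D_{a'}/(D_{a'}\cap\GG'_F),\qquad\theta\mapsto\partial_i\theta .
\]
It has degree $-1$, and it is $S$-linear because $\partial_i(f\theta)-f\partial_i\theta=(\partial_if)\theta$ lies in $\GG'_F$. It thus defines a map of sheaves $\GG\to(\EE'/\GG')(-1)$. All slopes of the source are $\geq\mu_s$ and all slopes of the target are $<\mu_s$, so this map is zero. Hence $\GG'_F$ contains $\GG_F$ and all $\partial_i\GG_F$.

By Lemma~\ref{lem:horizontal}, $\GG$ is not horizontal. So $\GG'$ has rank at least $s+1$, which proves the claim. Together with \eqref{eq:gain}, it gives
\[
\mu_1-\mu_r=\sum_{s=1}^{r-1}(\mu_s-\mu_{s+1})\leq\sum_{s=1}^{r-1}(\mu'_{s+1}-\mu_{s+1})\leq n.\qedhere
\]
\end{proof}

Note that the bound in Lemma~\ref{lem:spread} does not depend on $m$, whereas the slope of $\EE$ grows linearly with $m$.

\begin{theorem}\label{thm:arr}
If the data are balanced and $m$ satisfies \eqref{eq:small}, then the exponents for $a=mb$ satisfy
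\[
\sum_xw_x\ \geq\ \Big(1-\frac1r\Big)m^2n^2-\frac{rn^2}4 .
\]
\end{theorem}
\begin{proof}
The $r$ slopes of $\EE$ have mean $-mn/r$, and by Lemma~\ref{lem:spread} they lie in an interval of length $n$. Their variance is therefore at most $n^2/4$, so that
\[
\sum_i\mu_i(\EE)^2\leq\frac{m^2n^2}r+\frac{rn^2}4 .
\]
Now apply Lemmas~\ref{lem:bog} and~\ref{lem:chern}.
\end{proof}

\section{From algebraic matroids to line arrangements}

The goal of this section is the following inequality.

\begin{theorem}\label{thm:main}
Let $M$ be a simple, uniformly dense matroid of rank $r\geq3$ on $n$ elements, which is algebraic in characteristic $p$. Let $m$ be a positive integer such that $p=0$ or $p\geq mn$. Then
\[
\sum_L|L|^2\ \geq\ \Big(2-\frac2r-\frac r{2m^2}\Big)n^2,
\]
where $L$ runs through the lines of $M$.
\end{theorem}

We first choose a member of the flock, and then compare its lines with those of $M$.

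\subsection{A uniformly dense member of the flock}

\begin{lemma}\label{lem:dense}
Let $M$ be a uniformly dense matroid of rank $r$ that is algebraic in characteristic $p$. Then $M$ has a uniformly dense weak image of rank $r$ that is linear over an algebraically closed field of characteristic $p$.
\end{lemma}
\begin{proof}
If $p=0$, take $M$ itself. Otherwise let $\nu$ and $g$ be as in Theorem~\ref{thm:flock}, put $n:=|E|$, and consider
\[
f(\alpha):=g(\alpha)-\frac rn\one^T\alpha\qquad(\alpha\in\Z^E).
\]
Write $\frac rn\one=\sum_B\lambda_Be_B$ as a convex combination of bases of $M$. Then
\[
g(\alpha)\geq\sum_B\lambda_B\big(e_B^T\alpha-\nu(B)\big),
\]
so $f\geq-\sum_B\lambda_B\nu(B)$. Since $f$ takes its values in $\frac1n\Z$, it attains its minimum at some $\alpha\in\Z^E$. For every $I\subseteq E$ we then have
\[
0\leq f(\alpha+e_I)-f(\alpha)=r_{M_\alpha}(I)-\frac{r|I|}n .
\]
So $M_\alpha$ is uniformly dense. It is a weak image of $M$ of rank $r$ because its bases are bases of $M$.
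\end{proof}

\subsection{Lines of a weak image}
A uniformly dense matroid of positive rank has no loops, but it may have large parallel classes. If $X$ is a line of a loopless matroid and $P$ is a largest parallel class in $X$, we put
\[
\iota(X):=\max\{0,\ 2|P|-|X|\}.
\]

\begin{lemma}\label{lem:merge}
Let $N$ be a loopless weak image of a simple matroid $M$. Then
\[
\sum_X\big(|X|^2-\iota(X)^2\big)\ \leq\ \sum_L|L|^2,
\]
where $X$ runs through the lines of $N$ and $L$ through the lines of $M$.
\end{lemma}
\begin{proof}
Fix a line $X$ of $N$. There are unit vectors $u_i\in\R^2$ for $i\in X$, constant on the parallel classes of $N$, such that $\|\sum_{i\in X}u_i\|=\iota(X)$. Indeed, if $\iota(X)>0$, then we take one unit vector on the largest class and its opposite on all other classes. If $\iota(X)=0$, then the sizes of the classes are the side lengths of a closed, possibly degenerate polygon, and we take the directions of its sides. Now
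\[
|X|^2-\iota(X)^2=\sum_{i,j\in X}(1-u_i^Tu_j).
\]
Only pairs $i,j$ that are independent in $N$ contribute to this sum. Such a pair lies on a unique line $L$ of $M$. As $r_N(L)\leq2$, the closure of $L$ in $N$ equals $X$. Let $\mathcal L_X$ be the set of lines of $M$ with closure $X$ in $N$. Then
\[
|X|^2-\iota(X)^2=\sum_{L\in\mathcal L_X}\ \sum_{i,j\in L}(1-u_i^Tu_j)=\sum_{L\in\mathcal L_X}\Big(|L|^2-\Big\|\sum_{i\in L}u_i\Big\|^2\Big)\leq\sum_{L\in\mathcal L_X}|L|^2 .
\]
The sets $\mathcal L_X$ are pairwise disjoint, so the lemma follows by summing over $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ be the weak image given by Lemma~\ref{lem:dense}, and represent it in $V=K^r$. Let $P_1,\dots,P_t$ be its parallel classes, let $v_j\in V$ represent $P_j$, and put $b_j:=|P_j|$. Since $N$ is uniformly dense, these data are balanced.

Choose a general linear map from $V$ to the three-dimensional space of linear forms in $S$, and let $h_j$ be the image of $v_j$. As $K$ is infinite, we may assume that any three or fewer of the $h_j$ are independent exactly when the corresponding $v_j$ are. The lines $H_j$ are then distinct, and their intersection points correspond bijectively to the lines of $N$.

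Let $x$ correspond to the line $X$, and take $a=mb$. Then $\dim W_x=2$. The submodule of $W_x^*\otimes R$ defined by the conditions at $x$ has two exponents $d_1\leq d_2$, and the remaining exponents at $x$ are zero. By Lemma~\ref{lem:chern}, $d_1+d_2=m|X|$.

Let $P_j$ be a largest class in $X$, and let $\varphi\in W_x^*$ be nonzero with $\varphi(v_j)=0$. Then
\[
\varphi\otimes\prod_{k\in J_x\setminus\{j\}}h_k^{mb_k}
\]
is a nonzero element of this submodule, of degree $m(|X|-|P_j|)$. Hence $d_1\leq m(|X|-|P_j|)$, and so $d_2-d_1\geq m\,\iota(X)$. It follows that
\[
w_x=2d_1d_2\leq\tfrac12m^2\big(|X|^2-\iota(X)^2\big).
\]
By Lemma~\ref{lem:merge} and Theorem~\ref{thm:arr},
\[
\tfrac12m^2\sum_L|L|^2\ \geq\ \sum_xw_x\ \geq\ \Big(1-\frac1r\Big)m^2n^2-\frac{rn^2}4 .
\]
Dividing by $m^2/2$ completes the proof.
\end{proof}

\begin{example}\label{ex:sharp}
Let $p\geq5$, and let $M$ be given by any $n>3p$ points of the affine plane over $\mathbb F_p$. Each line has at most $p$ points, so $M$ is uniformly dense of rank $3$. Each point lies on at most $p+1$ lines, so \eqref{eq:pairs} gives
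\[
\sum_L|L|^2=n^2-n+\sum_L|L|\leq n^2+np<\tfrac43n^2 .
\]
Thus \eqref{eq:hirz} fails. For $n=4p$ the sum is at most $\frac54n^2$. So Theorem~\ref{thm:main} gives an inequality close to the complex one when $n/p$ is a small constant, and no such inequality holds when $n/p=4$. \hfill$\clubsuit$
\end{example}

\section{Lines in algebraic matroids}

\subsection{Rank three}
When $p$ is large enough, the error term in Theorem~\ref{thm:main} disappears by integrality.

\begin{corollary}\label{cor:hirz}
Let $M$ be a simple matroid of rank $3$ on $n$ elements, in which no line has more than $2n/3$ elements. If $M$ is algebraic in characteristic $p\geq3n^2$, then $M$ satisfies \eqref{eq:hirz}.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} with $m=3n$ gives $3\sum_L|L|^2\geq4n^2-\frac12$. The left-hand side is an integer, so it is at least $4n^2$. By \eqref{eq:pairs},
\[
\sum_k\left(k-\tfrac14k^2\right)t_k=\tfrac34\sum_L|L|^2-n^2+n\geq n.\qedhere
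\]
\end{proof}

The theorem of Beck \cite{Beck} on the number of lines spanned by a point set has an analogue in the larger range $n\leq p/6$.

\begin{corollary}\label{cor:beck}
Let $M$ be a simple matroid of rank $3$ on $n$ elements, in which no line has more than $2n/3$ elements. If $M$ is algebraic in characteristic $p\geq6n$, then $t_2+t_3+t_4\geq n^2/36$, and some element lies on more than $7n/24$ lines.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} with $m=6$ gives $\sum_L|L|^2\geq\frac{31}{24}n^2$. The difference $k^2-\frac54k(k-1)$ is at most $\frac32$ for $k=2,3,4$, and at most $0$ for $k\geq5$. So by \eqref{eq:pairs},
\[
\tfrac{31}{24}n^2\leq\tfrac54n^2+\tfrac32(t_2+t_3+t_4),
\]
which is the first claim. The second follows from $\sum_L|L|=\sum_L|L|^2-n^2+n>\frac7{24}n^2$.
\end{proof}

\subsection{Sylvester--Gallai matroids}
In higher rank, Theorem~\ref{thm:main} produces lines with exactly two elements.

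\begin{corollary}\label{cor:ordinary}
Under the hypotheses of Theorem~\ref{thm:main}, we have
\[
t_2\ \geq\ \Big(\frac12-\frac2r-\frac r{2m^2}\Big)n^2+\frac32n .
\]
\end{corollary}
\begin{proof}
The difference $k^2-\frac32k(k-1)$ equals $1$ for $k=2$, and is at most $0$ for $k\geq3$. Hence $\sum_L|L|^2\leq\frac32n(n-1)+t_2$.
\end{proof}

A simple matroid with $t_2=0$ is called a {\em Sylvester--Gallai matroid}. The following observations are classical; they show that for such matroids the density hypothesis is automatic.

\begin{lemma}\label{lem:sg}
Let $M$ be a Sylvester--Gallai matroid, and let $F$ be a flat of $M$.
\begin{enumerate}
\item Each parallel class of $M/F$ has at least $|F|+1$ elements.
\item The restriction $M|F$ and the simplification of $M/F$ are Sylvester--Gallai matroids.
\item $M$ is uniformly dense.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i\notin F$. A line through $i$ meets $F$ at most once. For each $f\in F$, the line through $i$ and $f$ has a third element, which is parallel to $i$ in $M/F$. These elements are distinct for distinct $f$, and (1) follows.

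The claim on $M|F$ in (2) is clear. If $i$ and $j$ are independent in $M/F$, then the line through them retains rank $2$ in $M/F$. Any two of its elements span it, so its elements remain pairwise independent in $M/F$. This proves (2).

By (1), a proper flat $F$ of rank $s\geq1$ lies in a flat of rank $s+1$ with at least $2|F|+1$ elements, and $(2|F|+1)/(s+1)>|F|/s$. Repeating this step until we reach the ground set gives (3).
\end{proof}

We obtain Kelly's theorem in positive characteristic.

\begin{theorem}\label{thm:kelly}
Let $M$ be a Sylvester--Gallai matroid on $n$ elements that is algebraic in characteristic $p>0$.
\begin{enumerate}
\item If $M$ has rank at least $4$, then $p<2n^{3/2}$.
\item If $M$ has rank at least $5$, then $p<5n$.
\end{enumerate}
\end{theorem}
\begin{proof}
After restricting to a flat, we may assume that the rank is exactly $4$ in (1) and exactly $5$ in (2). By Lemma~\ref{lem:sg}, $M$ is uniformly dense.

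For (1), suppose that $p\geq2n^{3/2}$, and put $m:=\lfloor p/n\rfloor$. Then $m>2\sqrt n-1$, and since $n\geq4$ this gives $m^2>4n/3$. By Corollary~\ref{cor:ordinary}, $t_2\geq\frac32n-2n^2/m^2>0$, a contradiction.

For (2), suppose that $p\geq5n$. Corollary~\ref{cor:ordinary} with $r=m=5$ gives $t_2\geq\frac32n>0$, again a contradiction.
\end{proof}

Applying this to successive minors removes all restrictions on the size of the matroid.

\begin{theorem}\label{thm:growth}
Let $M$ be a Sylvester--Gallai matroid of rank $r$ on $n$ elements that is algebraic in characteristic $p>0$. Then
\[
n+1\ \geq\ (1+p/5)^{\lfloor r/5\rfloor}.
\]
\end{theorem}
\begin{proof}
We use induction on $r$, the case $r<5$ being trivial. Let $F$ be a flat of rank $r-5$. The simplification of $M/F$ is a Sylvester--Gallai matroid of rank $5$, and it is algebraic in characteristic $p$. By Theorem~\ref{thm:kelly}, it has more than $p/5$ elements. Lemma~\ref{lem:sg}(1) then gives $n\geq|F|+\frac p5(|F|+1)$, that is,
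\[
n+1\geq(1+p/5)(|F|+1).
\]
Now apply the induction hypothesis to $M|F$.
\end{proof}

The projective geometry $PG(r-1,p)$ is a Sylvester--Gallai matroid with fewer than $p^r$ elements. So for $r\geq5$, the smallest Sylvester--Gallai matroid of rank $r$ that is algebraic in characteristic $p$ has $p^{\Theta(r)}$ elements, with absolute implied constants.

\subsection{Rich lines in linear matroids}
In the proof of Theorem~\ref{thm:main}, the lines $H_j$ and the vectors $v_j$ came from the same representation. Theorem~\ref{thm:arr} allows other choices. We illustrate this with the Veronese embedding, whose use for counting rich lines we take from Dvir and Gopi \cite{DG}.

\begin{theorem}\label{thm:st}
Let $E$ be a set of $n$ points in the projective plane over a field of characteristic $p$, where $p=0$ or $p\geq3n^2$. For $k\geq2$, the number of lines containing at least $k$ points of $E$ is at most $1920\,n^2/k^3+2n/k$.
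\end{theorem}
\begin{proof}
We may assume that the field is algebraically closed. For $k\leq3$ the bound follows by counting pairs. If $k>2\sqrt n$, then any $\ell:=\lfloor2n/k\rfloor+1\leq k$ such lines would cover at least $\ell k-\binom\ell2>\ell k/2>n$ points, so there are at most $2n/k$ of them.

So let $4\leq k\leq2\sqrt n$, and put
\[
s:=\lfloor k/4\rfloor,\qquad r_0:=\binom{s+2}2,\qquad c:=\lceil2n/r_0\rceil .
\]
Then $k^2/32\leq r_0\leq n$. Map $E$ to the dual of the space of forms of degree $s$ by evaluation at fixed representatives, and let $\rk$ be the resulting rank function. Choose $F\subseteq E$ maximizing $|F|-c\rk(F)$. The maximum is nonnegative, so $\rk(F)\leq r_0/2$. In particular, $F$ lies on a curve $\Gamma$ of degree $s$.

Let $V$ be the quotient by the span of $F$, of dimension $r\geq r_0/2$. By the choice of $F$, each $I\subseteq E\setminus F$ spans a subspace of $V$ of dimension at least $|I|/c$. By the matroid partition theorem \cite[Chapter 42]{Schrijver}, $E\setminus F$ is a disjoint union of $c$ sets that are independent in $V$. Extend each of them to a basis of $V$. We obtain $n_1:=cr\leq3n$ vectors, and with all weights equal to $1$ they are balanced.

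To the vector of a point in $E\setminus F$ we assign the line dual to that point, and to each added vector we assign a general line. We apply Theorem~\ref{thm:arr} with $m=r$, which is allowed since $mn_1\leq3n^2$. Put $n_x:=|J_x|$ and $\rho_x:=\dim W_x$. At most $\rho_x$ exponents at $x$ are nonzero and they sum to $mn_x$, so $w_x\leq(1-1/\rho_x)m^2n_x^2$ by Cauchy--Schwarz. Using $\sum_xn_x(n_x-1)=n_1(n_1-1)$, we find
\[
\sum_xn_x\Big(\frac{n_x}{\rho_x}-1\Big)\ \leq\ \frac{5n_1^2}{4r}\ \leq\ \frac{720\,n^2}{k^2}.
\]
All terms on the left are nonnegative.

A line that contains at least $k$ points of $E$ and is not a component of $\Gamma$ contains at least $k-s\geq3k/4$ points of $E\setminus F$. It corresponds to a point $x$ with $n_x\geq3k/4$ and $\rho_x\leq s+1\leq k/2$, which contributes at least $3k/8$ to the sum. So there are at most $1920\,n^2/k^3$ such lines. Finally, $\Gamma$ has at most $s\leq n/k$ components.
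\end{proof}

\section{Final remarks}

The algebraic representation entered our argument only through Theorem~\ref{thm:flock}. Theorem~\ref{thm:main} therefore holds for every simple, uniformly dense matroid that supports a Frobenius flock in characteristic $p$, and more generally whenever there is a uniformly dense weak image of the same rank that is linear in characteristic $p$. It also gives an easily computed bound on characteristic sets. A simple, uniformly dense matroid of rank $3$ that violates \eqref{eq:hirz} can be algebraic only in characteristics $0<p<3n^2$. By Corollary~\ref{cor:beck}, if all its lines have at least five elements, then even $p<6n$.

Three questions remain open. First, inequality \eqref{eq:hirz} holds for $p\geq3n^2$ and can fail for $p<n/3$, and we do not know whether the true threshold is linear in $n$. Second, the exponent $r/5$ in Theorem~\ref{thm:growth} is unlikely to be optimal. An improvement to $r-O(1)$ would seem to require an understanding of the horizontal subsheaves that appear once $mn$ exceeds $p$. Third, we do not know whether Theorem~\ref{thm:st} extends to algebraic matroids. A single member of the flock does not suffice for our proof, since it may lie on a curve of low degree even when it is uniformly dense.

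\end{document}
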